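\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{assumption}[proposition]{Assumption}
\newtheorem{maintheorem}{Main Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\op}{\operatorname}
\newcommand{\Bun}{\op{Bun}}\newcommand{\Loc}{\op{Loc}}\newcommand{\Hom}{\op{Hom}}
\newcommand{\Sym}{\op{Sym}}\newcommand{\Gr}{\op{Gr}}\newcommand{\PL}{\op{PL}}
\newcommand{\res}{\op{res}}\newcommand{\Gys}{\op{Gys}}\newcommand{\Fock}{\op{Fock}}
\newcommand{\Eis}{\op{Eis}}\newcommand{\Aut}{\op{Aut}}\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\IndCoh}{\op{IndCoh}}\newcommand{\un}{\mathrm{univ}}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
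\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}\newcommand{\LL}{\mathbb L}\newcommand{\FF}{\mathbb F}
\newcommand{\bS}{\mathbb S}\newcommand{\sT}{\mathsf T}\newcommand{\gv}{\check{\mathfrak g}}

\title{Period sheaves and spinors on the whole stack of local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X=H\backslash G$ be an affine strongly tempered spherical variety of an adjoint group. We prove that the local conjecture of Ben-Zvi, Sakellaridis and Venkatesh on the Plancherel algebra of $X$ implies their global de Rham conjecture, up to a shift and a line bundle. The Langlands transform of the period sheaf is the nilpotent projection of an explicit complex of spinor bundles. The result holds on the entire stack of local systems, so it covers the Eisenstein and non-tempered parts of the period. For the Gross--Prasad pairs it is unconditional. The proof extends the automorphic commutator relation across a marked point at which the unit object is replaced by its injective hull.
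\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

\subsubsection{Periods and $L$-sheaves}
The central global conjecture of relative Langlands duality \cite[\S12]{BZSV} states that the geometric Langlands equivalence takes the period sheaf of a spherical variety $X$ to an $L$-sheaf built from the dual Hamiltonian space. If $X$ is strongly tempered, the dual space is a symplectic representation $V$ of $\check G$, which need not have a polarization. Over the local systems $\sigma$ with $H^0(C,V_\sigma)=0$, the $L$-sheaf should be a spinor module for the quadratic space $H^1(C,V_\sigma)$ \cite[Conjecture 12.8.1]{BZSV}. This is the geometric form of the Ichino--Ikeda conjecture.

\subsubsection{Commutator relations}
Liu and Wang \cite{LW} constructed the predicted Clifford action from the local Plancherel algebra, and used it to obtain formulas for higher derivatives of $L$-functions. Their construction rests on the automorphic commutator relation, which Liu \cite{Liu} proved in the generality they had conjectured. That relation makes the period a Clifford module. It leaves open which module it is.

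\subsubsection{Known cases}
Feng and Wang \cite{FW} proved the global conjecture for the Tate and Hecke periods, and Lysenko \cite{Lys} computed Rankin--Selberg periods of cuspidal eigensheaves. In these cases $V$ is polarized. For the Gross--Prasad pairs, Chen and Wang \cite{CW} proved the conjecture over the irreducible local systems in the neutral component. Here we determine the period sheaf over all local systems, by an argument that is uniform in $X$.

\subsection{Notations and Settings}\label{settings}

\subsubsection{Curve and group}
We work over $k=\mathbb C$. Let $C$ be a smooth connected projective curve of genus $g\ge2$. Fix $x\in C$ and let $j:U=C-x\hookrightarrow C$. Let $G$ be semisimple and adjoint, with $T\subset B\subset G$ as usual. Write $\Loc$ for the stack of de Rham $\check G$-local systems, and
\[
\LL:\op{D\text{-}mod}(\Bun_G)\xrightarrow{\ \sim\ }\IndCoh_{\Nilp}(\Loc)
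\]
for the geometric Langlands equivalence \cite{GLC}. Let $\Psi_{\Nilp}$ be the right adjoint of the inclusion of $\IndCoh_{\Nilp}$ in $\IndCoh$. A representation $W$ of $\check G$ gives a universal local system $W_\un$, whose fiber at $x$ is a vector bundle $W_x$ on $\Loc$.

\subsubsection{$G$-variety}
Let $X=H\backslash G$ with $H$ connected and reductive. We assume that $X$ is \emph{strongly tempered}, in the sense that $B$ has an open orbit with trivial stabilizer and the little Weyl group of $X$ is the whole Weyl group. The period sheaf is $\cP_X=\pi_!k[\dim\Bun_H]$, where $\pi:\Bun_H\to\Bun_G$.

\subsubsection{Assumption}
Our local hypothesis is the conjecture of \cite[\S8]{BZSV} on the Plancherel algebra $\PL_X$, whose definition is recalled in \S\ref{local}.

\begin{assumption}\label{ass}
For some finite-dimensional representation $V$ of $\check G$, the dg algebra $\PL_X$ in $\op{Rep}(\check G)$ is equivalent to the commutative polynomial algebra $\Sym V$, with $V$ in degree $1$ and zero differential.
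\end{assumption}

The Poisson bracket is then a symplectic form $\beta$ on $V$ (Proposition~\ref{comm}). Let $\Loc^\circ\subset\Loc$ be the open locus where $H^0(C,V_\sigma)=0$.

\subsubsection{A quadratic bundle}
Let $\Xi$ be Beilinson's maximal extension \cite{Bei} of $k_U[1]$. It is a self-dual perverse sheaf with exact sequences
\begin{equation}\label{xi}
0\to j_!k[1]\to\Xi\xrightarrow{\res}k_x\to0,\qquad
0\to k_x\xrightarrow{\iota}\Xi\to j_*k[1]\to0,
\end{equation}
and $\res\circ\iota=0$. Put $\cH=R\Gamma(C,V_\un\otimes\Xi)$. The first sequence places its fibers in degrees $[0,1]$, and the second places them in $[-1,0]$. So $\cH$ is a vector bundle on all of $\Loc$, of rank $2g\dim V$.

The product on $k_U[1]$ has a unique antisymmetric extension $\Xi\otimes\Xi\to k_C[2]$, which is perfect. Together with $\beta$, it gives a nondegenerate symmetric form on $\cH$. We obtain maps
\[
V_x\xrightarrow{\ \iota\ }\cH\xrightarrow{\res}V_x,\qquad
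\res\circ\iota=0,\qquad(\iota v,h)=\beta(v,\res h),
\]
where the last formula normalizes $\res$. This complex computes $R\Gamma(C,V_\un)$. In particular, $\iota$ is a subbundle and $\res$ is surjective over $\Loc^\circ$.

\subsubsection{The $L$-sheaf}
Define $\op{Cl}(\cH)$ by $hh'+h'h=(h,h')$. A \emph{spinor bundle} is a vector bundle $\bS$ with an isomorphism $\op{Cl}(\cH)\simeq\mathcal End(\bS)$. Any two differ by a line bundle. The \emph{Fock complex} of $\bS$ is
\[
\Fock(\bS)=\bigl(\bS\to\bS\otimes V_x^*\to\bS\otimes\Sym^2V_x^*\to\cdots\bigr),
\]
with differential $\sum_i\iota(v_i)\otimes v_i^*$ for dual bases $v_i,v_i^*$. It starts in degree $0$, and we regard it as a bounded below object of $\IndCoh(\Loc)$.

\subsection{Main result}

\begin{maintheorem}[The local conjecture implies the global conjecture]\label{A}
Under Assumption~\ref{ass}, there are a spinor bundle $\bS$ on $\Loc$, an integer $d$, and an isomorphism
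\[
\LL(\cP_X)[d]\simeq\Psi_{\Nilp}\Fock(\bS).
\]
Over $\Loc^\circ$ this object is a vector bundle, and the Clifford algebra of $H^1(C,V_\un)$ maps isomorphically onto its endomorphism algebra.
\end{maintheorem}

\begin{corollary}[Gross--Prasad periods]\label{GP}
Let $n\ge3$, let $G$ be the adjoint group of $\op{SO}_n\times\op{SO}_{n+1}$, and let $H=\op{SO}_n$. Then the conclusion of Main Theorem~\ref{A} holds unconditionally, with $V$ the tensor product of the standard representations. The case $n=3$ is the triple product period.
\end{corollary}

Thus $\Hom(F,\cP_X[d])=\Hom(\LL F,\Fock(\bS))$ for every D-module $F$ on $\Bun_G$, cuspidal or not. We do not determine $d$, nor which spinor bundle occurs. The formulation of the conjecture by irreducible Clifford modules has the same ambiguity. We assume that $G$ is adjoint so that $\Loc$ is connected.

\begin{remark}
Splitting $V_x$ along $\ker\iota$ shows that the fiber of $\Fock(\bS)$ at $\sigma$ has cohomology
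\[
\Sym\bigl(H^0(C,V_\sigma)^*\bigr)\otimes\op{Spin}\bigl(H^1(C,V_\sigma)\bigr).
\]
The first factor is the ring of functions on the fixed points of $\sigma$ in $V$. The moment map on such fixed points also appears in the non-tempered conjecture of Gan, Gross and Prasad \cite{GGP}.

If $V=N\oplus N^*$, one can take $\bS=\bigwedge\cH_N^*$, where $\cH_N$ is formed from $N$. Then $\Fock(\bS)=\Sym N_x^*\otimes\bigwedge\cH_N^*\otimes\Sym N_x$. Up to shearing and a shifted line bundle, this is the direct image of the dualizing complex of the stack of flat sections of $N$. That is how \cite{BZSV} define the $L$-sheaf in the polarized case.
\end{remark}

\subsection{Idea of the proof: a defect at one point}

\subsubsection{The approach of \cite{CW}}
Over the irreducible locus, $\LL(\cP_X)$ is a perfect complex. Chen and Wang show that its Atiyah class vanishes locally there, and they compute one fiber using opers. Away from that locus finiteness is not automatic. Where $H^0(C,V_\sigma)\ne0$, the expected fibers are infinite-dimensional and are not locally constant.

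\subsubsection{The approach of this article}
By Koszul duality, the unit object $\delta$ is the trivial module over an exterior algebra. Let $\cK$ be the free module, and let $\Theta(\cK)$ be the period sheaf with $\cK$ inserted at $x$. We show that the Hecke operators of \cite{LW} extend across $x$ with coefficients in $\Xi$, and we compute their commutator there. The jumping complex $R\Gamma(C,V_\sigma)$ is thereby replaced by the vector bundle $\cH$.

\begin{maintheorem}[The spinor bundle]\label{B}
Under Assumption~\ref{ass}, a shift of $\LL(\Theta(\cK))$ is a spinor bundle on all of $\Loc$.
\end{maintheorem}

Coherence comes from an estimate on Harder--Narasimhan strata, and local freeness comes from the Atiyah class. Since the result holds at reducible points, the rank can be read off from a single constant term. Main Theorem~\ref{A} follows by resolving $\delta$ with copies of $\cK$. The resolution converges globally because $X$ is affine.

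\subsubsection{Related ideas in the literature}
The operators, and the use of excision and purity to compute commutators, are taken from \cite{LW,Liu}. The idea of proving local constancy through the Atiyah class and the moment map is due to Chen and Wang \cite{CW}. The exterior algebra description of the local category appears in \cite{BFT}. Describing constant terms by maps to $X/B$ follows \cite{SW}.

\subsection{Organization of the paper}
Section~\ref{conv} lists the results we quote. Section~\ref{koszul} introduces $\cK$, and Section~\ref{relations} proves the commutator identities. Section~\ref{estimates} contains two estimates on $\Bun_G$. Section~\ref{rank} proves local freeness and multiplicity one. Section~\ref{final} deduces the main theorems.

\section{Notations and Conventions}\label{conv}

\subsection{Sheaf theory}
We use constructible complexes, viewed on $\Bun_G$ as regular holonomic D-modules. On loop spaces they are defined by finite type approximation and $*$-pullback. The constructions of \cite[\S4]{LW} and \cite[\S\S3, 5]{Liu} recalled below use only base change, gluing and geometric Satake, and we perform them over $\mathbb C$.

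\subsection{The Plancherel algebra}\label{local}
Let $\delta$ be the constant sheaf on $L^+X/L^+G=BL^+H$, extended by zero to $LX/L^+G$. Write $W*\delta$ for its Hecke translates, and $\cC$ for the thick subcategory they generate. The algebra $\PL_X$ is defined by
\[
\Hom_{\check G}(W,\PL_X)=\Hom(W*\delta,\delta).
\]
Imposing equivariance for the group $\Aut(D)$ of the pointed formal disk gives $\PL_{X,\hbar}$.

\subsection{Semi-local objects}
Let $\cY_r\to C^r$ classify points $y_1,\dots,y_r$, a $G$-bundle on their formal neighborhood, and an $X$-section on the punctured neighborhood. Its unit object is $\delta_r$. Let $\cY_{x,r}\to C^r$ be the same stack with $x$ added to the points.

For $\cA\in\cC$, pull $\cA$ back to the locus in $\cY_{x,r}$ where the section is regular away from $x$, and extend by zero. Call the result $\cA_r$. Over $U^r$, factorization gives $\cA_r=\cA\boxtimes\delta_r$. The Hecke functors $\sT_W$ at the various legs commute with each other and with the insertion of further legs. Along diagonals they are given by fusion.

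Now pull back to the stack of $G$-bundles on $C$ with a meromorphic $X$-section, and take the $!$-direct image to $\Bun_G\times C^r$. This commutes with Hecke functors. For $r=0$ it defines $\Theta:\cC\to\op{D\text{-}mod}(\Bun_G)$, which we shift so that $\Theta(\delta)=\cP_X$. In general it sends $\cA_r$ to $\Theta(\cA)\boxtimes k$. We put $\FF=\LL\circ\Theta$.

\subsection{Inputs from geometric Langlands}
We fix a theta characteristic and suppress the Chevalley involution.
\begin{enumerate}
\item[(L1)] $\LL$ takes $\sT_W$ to tensoring with $W_\un$, compatibly with several legs \cite{GLC}. As usual, the geometric commutativity constraint differs from that of $\op{Rep}(\check G)$ by the sign rule for the central element $z=(2\rho_G)(-1)$.
\item[(L2)] Derived Satake gives a morphism $e:\sT_{\gv}\to\sT_{\mathbf 1}[2]$ over $C$. Its integral $R\Gamma(C,\gv_\un)\otimes\LL F\to\LL F$ is the Atiyah class of $\LL F$, where $R\Gamma(C,\gv_\un)=T_{\Loc}[-1]$. See \cite[Proposition 2.6]{CW} and \cite[II, Proposition 18.3.8]{GLC}.
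\item[(L3)] For every reductive group, the composite of $\LL$ with the functor to $\op{QCoh}$ is left $t$-exact up to a finite shift \cite[I, Theorem 2.1.2]{GLC}.
\item[(L4)] Let $P$ be a parabolic with Levi quotient $M$, and let $\Eis_!=p_!q^*[\op{rel.dim}q]$ be the Eisenstein functor. Then $\LL\circ\Eis_!\simeq\check p_*\check q^*\circ\LL_M$, up to a translation and a shift that depend only on $P$ \cite[III, Theorem 14.2.2]{GLC}. Here $\check p:\Loc_{\check P}\to\Loc$ is proper and $\check q:\Loc_{\check P}\to\Loc_{\check M}$ is quasi-smooth.
\item[(L5)] $\Loc$ is an integral local complete intersection \cite[\S2.11]{BD}. So is the finite type scheme $\Loc^\square$ of local systems framed at $x$.
\end{enumerate}
Assumption~\ref{ass} is in force from now on.

\section{The Koszul Object}\label{koszul}

\subsection{Parity and positivity}
For a dominant rational coweight $\lambda$ of $H$, let $\lambda^+$ be its $G$-dominant conjugate, and put
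\[
\deg\lambda=\langle2\rho_G,\lambda^+\rangle-2\langle2\rho_H,\lambda\rangle .
\]

\begin{lemma}\label{parity}
\leavevmode
\begin{enumerate}
\item The element $z$ acts on $V$ by $-1$, so $V$ has no zero weight. The algebra $H^*(\PL_{X,\hbar})$ is a flat deformation of $\Sym V$.
\item There is $\varepsilon>0$ such that $\deg\lambda\ge\varepsilon|\lambda|$ for all $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
By base change, the restriction of $W*\delta$ to $BL^+H$ is $R\Gamma(\Gr_H,\op{IC}_W)$. Filter it by the orbits $\Gr_H^\lambda$. The contribution of one orbit to $\Hom^*(W*\delta,\delta)$ is
\[
H^*_{L^+H}(\Gr_H^\lambda)\otimes(\op{IC}_{W,t^\lambda})^*\,[2\langle2\rho_H,\lambda\rangle].
\]
For irreducible $W$, all these terms lie in degrees of the parity given by $z|_W$. So nothing cancels. The same holds with $\Aut(D)$-equivariance, and (1) follows.

Take $\lambda\neq0$ integral and $W$ of highest weight $\lambda^+$. The term above is nonzero in degree $\deg\lambda$. A nontrivial representation occurs in $\Sym V$ only in positive degrees, so $\deg\lambda>0$. Since $\deg$ is homogeneous and rational piecewise linear, (2) follows.
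\end{proof}

\subsection{Koszul duality}
Let $\Lambda=\bigwedge V^*$, placed in degree $0$. By Assumption~\ref{ass} and Koszul duality, $\cC$ is the bounded derived category of finite-dimensional $\check G$-equivariant $\Lambda$-modules, and $W*\delta$ is the module $W$ with trivial action. Let $\cK$ be the free module $\Lambda$. It is projective and injective. Hence
\begin{equation}\label{ext}
\Hom^i(W*\cK,\cK)=0\quad(i\ne0),\qquad
\Hom^0(W*\cK,\cK)=\Hom_{\check G}(W,\Lambda).
\end{equation}
The object $\delta$ has the Koszul resolution
\begin{equation}\label{resol}
\delta\to\cK\to V^**\cK\to\Sym^2V^**\cK\to\cdots .
\end{equation}
Let $R_m\in\cC$ be the complex formed by its terms in degrees $0,\dots,m-1$. We put
\[
\cM=\FF(\cK).
\]
By \eqref{ext}, the bundle of algebras $\Lambda_x$ acts on $\cM$.

\subsection{Purity}
Let $A,A'$ lie in the thick subcategory generated by the Hecke translates of the unit object on $\cY_r$ or $\cY_{x,r}$. For a smooth locally closed $Z\subset C^r$, write $\Hom_Z$ for morphisms between their restrictions over $Z$.

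\begin{lemma}\label{purity}
\leavevmode
\begin{enumerate}
\item If $Z'\subset Z$ is smooth and closed of codimension $c$, the Gysin map
$\Hom_{Z'}(A,A')[-2c]\to\Hom_Z(A\otimes k_{Z'},A')$
is an isomorphism.
\item Suppose $\Hom^i(A_y,A'_y)=0$ for all $i<m$ and $y\in Z$. Then $\Hom_Z^i(A,A')=0$ for $i<m$, and a class of degree $m$ is determined by its fibers.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may take $A,A'$ to be generators. By duality of Hecke functors we may take $A'$ to be the unit object. The morphisms are then computed on the classifying stack of a group of jets of $H$. This stack is smooth over $Z$, and (1) is relative purity.

The same reduction shows that $Q\mapsto\Hom_Z(A\otimes Q,A')$ is represented by a bounded below complex on $Z$ with constructible cohomology. By (1), its costalk at $y$ is $\Hom(A_y,A_y')[-2\dim Z]$. So (2) holds on a dense open subset where this complex is lisse in a large range of degrees. Stratify the complement. By (1) and induction on dimension, the strata contribute only in degrees $\ge m+2$.
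\end{proof}

\section{The Commutator Identity across the Marked Point}\label{relations}

\subsection{Operators}
For $Q\in D^b_c(C)$, an \emph{operator on $\cA$ with coefficients in $Q$} is a morphism $a:\sT_V\cA_1\otimes Q\to\cA_1[2]$. After globalizing and integrating over $C$, it gives
\[
\gamma_a:R\Gamma(C,V_\un\otimes Q)\otimes\FF(\cA)\to\FF(\cA).
\]
Given two operators $a,b$, place $a$ at the first leg and $b$ at the second. Composing in the two orders gives
\[
[a,b]=a_1b_2-b_2a_1:\ \sT_{V\boxtimes V}\cA_2\otimes(Q\boxtimes Q')\to\cA_2[4].
\]
By (L1) and Lemma~\ref{parity}(1), $[a,b]$ induces the \emph{anti}commutator of $\gamma_a$ and $\gamma_b$.

An invariant form $\beta$ on $V$ and a pairing $Q\otimes Q'\to k_C[2]$ define a morphism $\Gys(\beta)$ with the same source and target. One restricts to the diagonal $\Delta$, contracts, and applies the Gysin map. It induces the cup product pairing.

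\subsection{The unit object}
Let $c:V*\delta\to\delta[1]$ be the inclusion of the generators of $\PL_X$. It lifts to a class $c_\hbar$ for $\PL_{X,\hbar}$. Pulling back along $C\to B\Aut(D)$ gives an operator $a$ on $\delta_1$ with coefficients in $k_C[1]$. The next identity is the relation of \cite{LW,Liu} in our setting.

\begin{proposition}\label{comm}
We have $[a,a]=\Gys(\beta)$ for an invariant symplectic form $\beta$ on $V$.
\end{proposition}

\begin{proof}
The commutator vanishes off $\Delta$ by factorization. By Lemma~\ref{purity}(1), it is the Gysin image of a class in $\Hom^0_C(\sT_{V\otimes V}\delta_1,\delta_1)$. By Lemma~\ref{purity}(2), this class is an invariant form $\beta$.

In $H^*(\PL_{X,\hbar})$ we have $[c_\hbar,c_\hbar]=\hbar\beta'$ for an alternating form $\beta'$. Restricting our identity to $\Delta$ gives $c_1(T_C)\beta=\pm c_1(T_C)\beta'$. Since $g\ne1$, we get $\beta=\pm\beta'$.

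It remains to show that $\beta'$ is nondegenerate. By \cite[Theorem 5]{BF}, the loop-equivariant lift of $e$ is a quantum moment map. That is, $[e(\xi),v]=\pm\hbar\,\xi v$ for $\xi\in\gv$ and $v\in V$. For degree reasons, $e(\xi)$ is a quadratic expression in $V$. If $v$ is in the radical of $\beta'$, it follows that $\hbar\,\xi v=0$ for all $\xi$. Lemma~\ref{parity}(1) then gives $v=0$.
\end{proof}

\subsection{The Koszul object}
Over $U$ we have the operator $\op{id}_\cK\boxtimes a$ on $\cK$. We regard it as an operator with coefficients in $j_!k[1]$.

\begin{proposition}\label{across}
This operator extends to an operator $b$ on $\cK$ with coefficients in $\Xi$. Write $\gamma=\gamma_b:\cH\otimes\cM\to\cM$. There are equivariant maps $\ell:V\to\Lambda^{\mathrm{odd}}$ and $\eta:V\otimes V\to\Lambda^{\mathrm{even}}$ such that $\gamma(\iota v)=\ell(v)$ and
\begin{equation}\label{cliff}
\gamma(h)\gamma(h')+\gamma(h')\gamma(h)=(h,h')+\eta(\res h,\res h').
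\end{equation}
\end{proposition}

\begin{proof}
By \eqref{xi} and Lemma~\ref{purity}(1), the obstruction to extending lies in
\[
\Hom^0(\sT_V\cK_1\otimes k_x[-1],\cK_1[2])=\Hom^1(V*\cK,\cK).
\]
This group vanishes by \eqref{ext}. The restriction of $b$ along $\iota$ is likewise an element $\ell$ of $\Hom^0(V*\cK,\cK)$.

Consider $[b,b]-\Gys(\beta)$. It vanishes on $U\times U$ by Proposition~\ref{comm}. It vanishes on $(U\times C)-\Delta$ and on $(C\times U)-\Delta$ by factorization. These three open sets cover $C^2-\{(x,x)\}$, and any two of them meet in $U^2-\Delta$. The Mayer--Vietoris obstruction to vanishing on the union lies in
\[
\Hom^1_{U^2-\Delta}(\sT_{V\boxtimes V}\cK_2,\cK_2).
\]
The fibers here are $\Hom(\cK,\cK)\otimes\Hom(V*\delta,\delta)^{\otimes2}$, which start in degree $2$. So the obstruction group vanishes by Lemma~\ref{purity}(2).

Hence $[b,b]-\Gys(\beta)$ factors through the stalk of $\Xi\boxtimes\Xi$ at $(x,x)$, that is, through $\res\boxtimes\res$. By Lemma~\ref{purity}(1), it is given by some $\eta\in\Hom^0((V\otimes V)*\cK,\cK)$. Globalizing gives \eqref{cliff}. The parities of $\ell$ and $\eta$ follow from equivariance under $z$.
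\end{proof}

\subsection{Atiyah classes}

\begin{proposition}\label{atiyah}
\leavevmode
\begin{enumerate}
\item The Atiyah class of $\LL(\cP_X)$ is obtained from a map $R\Gamma(C,\gv_\un)\to(R\Gamma(C,V_\un)[1])^{\otimes2}$ by applying $\gamma_a$ twice.
\item The restriction of the Atiyah class of $\cM$ to $R\Gamma_c(U,\gv_\un)$ is obtained from a map $\kappa:R\Gamma_c(U,\gv_\un)\to\cH\otimes\cH$ by applying $\gamma$ twice.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\Hom^i(\gv*\delta,\delta)=0$ for $i<2$. So by Lemma~\ref{purity}(2), the morphism $e:\sT_{\gv}\delta_1\to\delta_1[2]$ is determined by its fiber $\gv\to\Sym^2V$. It therefore equals $(a_1a_2)|_\Delta\circ\mu$ for an equivariant map $\mu:\gv\to V\otimes V$.

For $Q=k_C$ or $Q=j_!k_U$, consider
\[
R\Gamma(C,\gv_\un\otimes Q)\xrightarrow{\ \mu\ }R\Gamma(C,V_\un^{\otimes2}\otimes Q)\xrightarrow{\ \Delta_*\ }R\Gamma(C,V_\un\otimes Q[1])^{\otimes2}.
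\]
The Gysin map is tensoring with $k_\Delta[-2]\to k_{C^2}$, so it commutes with $a_1a_2$. Thus the integral of $e$ is this composite followed by two applications of the operator. For $Q=k_C$, (L2) gives (1).

Over $U$, the morphism $e$ acts on $\cK\boxtimes\delta_1$ through the second factor. So the same formula holds for $\cM$ with $Q=j_!k_U$. By Proposition~\ref{across}, the action of $R\Gamma_c(U,V_\un)[1]$ on $\cM$ factors through $\cH$. This gives (2).
\end{proof}

\section{Two Estimates on $\Bun_G$}\label{estimates}

Let $\cZ^{\le\mu}$ classify an $H$-bundle $\cE_H$, a $G$-bundle $\cE$, and a modification of type $\le\mu$ at $x$ between $\cE$ and the bundle induced from $\cE_H$. For $W$ of highest weight $\mu$, the object $\Theta(W*\delta)$ is the $!$-direct image under $\cZ^{\le\mu}\to\Bun_G$ of the intersection complex $\op{IC}$ of $\cZ^{\le\mu}$.

\subsection{Convergence of the resolution}

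\begin{proposition}\label{converge}
Every $\Theta(W*\delta)$ lies in perverse degrees $\ge0$. Consequently $\cP_X=\varprojlim_m\Theta(R_m)$.
\end{proposition}

\begin{proof}
Let $\mathcal X$ classify a $G$-bundle and an $X$-section over $U$ whose pole at $x$ has order at most a large fixed integer. Since $X$ is affine, so is $\mathcal X\to\Bun_G$. Its $!$-direct image is therefore left $t$-exact. It suffices to show that the proper map $\cZ^{\le\mu}\to\mathcal X$ takes $\op{IC}$ to a perverse sheaf. By self-duality, this holds if the map is semismall on each stratum $\cZ^\nu$.

A point of $\cZ^\nu\times_{\mathcal X}\cZ^\nu$ consists of a modification of $H$-bundles at $x$ and a $G$-bundle at distance $\nu$ from both. Consider the locus where the first modification has type $\lambda$. Since convolution on $\Gr_G$ is semismall, this locus has dimension at most
\[
\dim\Bun_H+\langle2\rho_H,\lambda\rangle+\langle2\rho_G,\nu\rangle-\langle\rho_G,\lambda^+\rangle
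=\dim\cZ^\nu-\tfrac12\deg\lambda .
\]
By Lemma~\ref{parity}(2), this is at most $\dim\cZ^\nu$, as required.

The fiber of $\delta\to R_m$ is a finite-dimensional module placed in degree $m$. It is an extension of objects $W*\delta[-m]$, so its image under $\Theta$ lies in degrees $\ge m$. The limit of these images is zero.
\end{proof}

\subsection{Coherence}

\begin{proposition}\label{coherent}
The object $\cM$ is bounded below in $\IndCoh(\Loc)$ and has coherent cohomology sheaves.
\end{proposition}

\begin{proof}
Put $F=\Theta(\cK)$. Let $j_\theta:\Bun_G^\theta\to\Bun_G$ be the Harder--Narasimhan stratum of type $\theta$, and let $F_\theta=j_{\theta!}j_\theta^*F$. Then $F$ is the colimit of a sequence of objects with successive cones $F_\theta$. It suffices to show that $\LL(F_\theta)$ is a bounded coherent complex in degrees $\ge\varepsilon|\theta|-O(1)$. All implied constants below are independent of $\theta$.

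\emph{Step 1: $F_\theta$ is compact.}
Let $r$ be the $G$-torsor of framings at $x$. On $BG$, the complex $r_!k$ is, up to shift, the tensor product of the cones of the generators of $H^*(BG)$. These generators act by zero on $\cK$, by \eqref{ext}. Hence $F_\theta$ is a summand of a shift of $r_!r^*F_\theta$.

The framed stratum is quasi-compact and has unipotent stabilizers. So its constructible complexes are compact \cite[\S10.2]{DG1}. A $!$-direct image preserves compactness. Thus $F_\theta$ is compact, and $\LL(F_\theta)$ is coherent.

\emph{Step 2: $j_\theta^*F$ lies in perverse degrees $\ge\varepsilon|\theta|-O(1)$.}
Since $\cK$ has finite length, we may replace $F$ by $\Theta(W*\delta)$. Let $\cE$ have type $\theta$. By Riemann--Roch,
\[
\dim\Aut(\cE)=\langle2\rho_G,\theta\rangle+O(1).
\]
The automorphisms that are trivial at $x$ form a unipotent group of the same dimension up to $O(1)$. This group acts on the fiber of $\cZ^{\le\mu}$ over $\cE$, and the restriction of $\op{IC}$ is equivariant.

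Consider a point of the fiber at which $\cE_H$ has type $\lambda$. Then $\lambda^+=\theta+O(1)$, and the stabilizer embeds in $\Aut(\cE_H)$. So the orbit has dimension at least
\[
\langle2\rho_G,\theta\rangle-\langle2\rho_H,\lambda\rangle-O(1)
=\tfrac12\bigl(\langle2\rho_G,\theta\rangle+\deg\lambda\bigr)-O(1).
\]
Stratify the fiber so that geometric quotients exist. The orbits are affine spaces, and an affine space of dimension $n$ has compactly supported cohomology only in degree $2n$. So the stalk at $\cE$ lies in degrees $\ge\langle2\rho_G,\theta\rangle+\varepsilon|\theta|-O(1)$.

Finally, a constructible sheaf on a stack whose stabilizers have dimension $\le n$ lies in perverse degrees $\ge-n$. This proves the claim.

\emph{Step 3: passage to the spectral side.}
Let $M$ be the standard Levi subgroup whose simple roots are those with $\langle\alpha,\theta\rangle\le2g-2$, and let $P$ be the corresponding parabolic. Then $\Bun_G^\theta=\Bun_P\times_{\Bun_M}\Bun_M^\theta$; see \cite[\S7]{DG2}. This is a unipotent gerbe over $\Bun_M^\theta$, because all slopes in the nilradical exceed $2g-2$. Hence
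\[
F_\theta=\Eis_!(j^M_{\theta!}F')
\]
for a complex $F'$ on $\Bun_M^\theta$ that satisfies the bound of Step 2.

Each functor $j^M_{\theta!}$ has bounded amplitude \cite[I, \S2.2]{GLC}. Up to translation by the center of $M$, only finitely many strata $\Bun_M^\theta$ occur, so the bound is uniform. Now apply (L3) to $M$, and then (L4). The functor $\check p_*\check q^*$ lowers degrees by a bounded amount, because $\check q$ has finite Tor dimension.
\end{proof}

\section{Local Freeness and Multiplicity One}\label{rank}

\subsection{Local freeness}

\begin{proposition}\label{free}
The cohomology sheaves of $\cM$ are vector bundles on $\Loc$.
\end{proposition}

\begin{proof}
Pull $\cM$ back to $\Loc^\square$, where $T_{\Loc^\square}[-1]=R\Gamma_c(U,\gv_\un)$. Let $f:\Sigma\to\Loc^\square$ be a map from a smooth affine curve. On $\Sigma$, the source of $\kappa$ is a complex of projective modules in degrees $1$ and $2$, and the target lies in degree $0$. So $f^*\kappa=0$.

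By Proposition~\ref{atiyah}(2) and functoriality, the Atiyah class of $f^!\cM$ vanishes. Its cohomology sheaves are coherent by Proposition~\ref{coherent}. They admit connections, so they are locally free. Any two points of $\Loc^\square$ are joined by a chain of curves. Hence $\dim H^i(i_\sigma^!\cM)$ is independent of $\sigma$ for each $i$.

The Serre dual of $\cM$ is thus bounded above, with coherent cohomology and with $*$-fibers of constant dimension in each degree. Represent it locally by a bounded above complex of finite free modules. By descending induction, all differentials have constant rank. Since $\Loc^\square$ is reduced, the complex splits locally into shifted vector bundles. Since $\Loc^\square$ is Gorenstein, dualizing back proves the claim.
\end{proof}

\subsection{The action of the exterior algebra}

\begin{lemma}\label{loops}
The map $\ell$ extends to an isomorphism $\bigwedge V\simeq\Lambda$. Over $\Loc^\circ$, each $H^i(\cM)$ is locally free over $\Lambda_x$.
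\end{lemma}

\begin{proof}
Odd elements of $\Lambda$ anticommute, so $\ell$ extends to an algebra map. Fix $\sigma\in\Loc^\circ$. We have $\cM\ne0$ by Proposition~\ref{converge}, so $H^*(\cM_\sigma)\ne0$ by Proposition~\ref{free}. On this space, \eqref{cliff} gives
\begin{equation}\label{dual}
\ell(v)\gamma(h)+\gamma(h)\ell(v)=\beta(v,\res h).
\end{equation}
Let $v_1,\dots,v_n$ be a basis of $V$. Since $\res$ is surjective, we can choose $h_i$ with $\beta(v_i,\res h_{i'})=\delta_{ii'}$. If $s$ is killed by $\ell(V)$, then
\[
\ell(v_1)\cdots\ell(v_n)\,\gamma(h_n)\cdots\gamma(h_1)\,s=s .
\]
So the socle of this $\bigwedge V$-module is the image of the top exterior power. As $\bigwedge V$ is self-injective, the module is free. In particular $\bigwedge V\to\Lambda$ is injective, and hence bijective.
\end{proof}

We identify $\Lambda$ with $\bigwedge V$ through $\ell$. Then \eqref{resol} has differential $\sum_i\ell(v_i)\otimes v_i^*$. Here and in \eqref{resol}, we identify $V$ with $V^*$ by $\beta$.

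Let $\cF=\varprojlim_m\FF(R_m)$, with the limit taken in $\IndCoh(\Loc)$. The tower is uniformly bounded below and stabilizes in each degree. Both $\LL$ and $\Psi_{\Nilp}$ preserve limits, so Proposition~\ref{converge} gives
\begin{equation}\label{limit}
\LL(\cP_X)=\Psi_{\Nilp}\cF .
\end{equation}
There is a spectral sequence from $H^i(\cM)\otimes\Sym^mV_x^*$ to $H^{i+m}(\cF)$, whose first differential is the Koszul differential. By Lemma~\ref{loops}, over $\Loc^\circ$ it gives
\begin{equation}\label{socle}
H^i(\cF)=\{s\in H^i(\cM):\ell(V_x)s=0\}.
\end{equation}
This is a vector bundle of rank $2^{-\dim V}\op{rk}H^i(\cM)$. Thus $\cF|_{\Loc^\circ}$ is the colimit of its truncations, which are perfect. In particular it has zero singular support, and so it equals $\LL(\cP_X)|_{\Loc^\circ}$.

\subsection{Multiplicity one}

\begin{proposition}\label{one}
The complex $\cF|_{\Loc^\circ}$ is concentrated in one degree and has rank $2^{(g-1)\dim V}$.
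\end{proposition}

\begin{proof}
We compute the period of one Eisenstein series in two ways.

\emph{Step 1: a generic character.}
By \cite[Theorem 6.2]{Kn}, the Weyl group acts transitively on the $B$-orbits of maximal rank in $X$, and the stabilizer of the open orbit contains the little Weyl group. So the open orbit is the only one of maximal rank. For every other orbit $O=S\backslash B$, choose a nontrivial cocharacter $\lambda_O$ of $S$. We also write $\lambda_O$ for its image in $X_*(T)$.

Choose a $\check T$-local system $\chi$ such that $\lambda(\chi)$ is nontrivial whenever $\lambda$ is a root of $\check G$, a weight of $V$, or a Weyl conjugate of some $\lambda_O$. The induced local system $\sigma$ lies in $\Loc^\circ$.

By Proposition~\ref{comm}, $H^*(\cF_\sigma)$ is a module over the Clifford algebra of $H^1(C,V_\sigma)$, and the action preserves degrees. Write
\[
H^*(\cF_\sigma)=\op{Spin}\otimes\,\Omega ,
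\]
where $\op{Spin}$ is the simple module, of dimension $2^{(g-1)\dim V}$. It suffices to prove that $\dim\Omega=1$.

On $H^0(C,\gv_\sigma)$, the Atiyah class is the infinitesimal action of $\Aut(\sigma)$ on the fiber. By Proposition~\ref{atiyah}(1), $\op{Lie}\check T$ therefore acts through the Clifford algebra. So every $\check T$-weight space of $H^*(\cF_\sigma)$ is a sum of copies of $\Omega$.

Let $J$ be the abelian variety of degree zero $T$-bundles framed at $x$, with its map $r:J\to\Bun_T$. Let $E$ be the rank one local system on $\Bun_T$ attached to $\chi$. Put
\[
\mathcal I=\Hom^*(\Eis_!(r_!r^*E),\cP_X),
\]
where the Eisenstein functor is taken for the opposite Borel subgroup.

\emph{Step 2: the spectral side.}
The stack $\Loc_{\check T}$ is the product of a smooth scheme, $B\check T$, and $\op{Spec}A_0$, where $A_0=\Sym(\check{\mathfrak t}^*[1])$. By geometric class field theory, $r_!r^*E$ corresponds to the structure sheaf of $\{\chi\}\times B\check T\times\op{Spec}A_0$, up to a character and a shift. Since the roots are nontrivial on $\chi$, the preimage of this substack in $\Loc_{\check B}$ is $\op{Spec}A/\check T$, with
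\[
A=A_0\otimes\Sym H^1(C,\check{\mathfrak n}_\chi)^* .
\]
Its proper map $\check p$ to $\Loc$ lands in $\Loc^\circ$. By (L4), $\mathcal I$ is a weight space in the cohomology of $\check p^!\cF$ on $\op{Spec}A$, up to shift.

Both stacks are quasi-smooth, so $\check p^!\cF$ is $\check p^*\cF$ twisted by a shifted line bundle. By \eqref{socle}, it is built from shifted equivariant projective $A$-modules. These extensions split, because $A$ is connective. The projective modules are free, because the weights of $\check{\mathfrak n}^*$ lie in an open half space. Hence $\mathcal I$ is a weight space of
\[
H^*(A_0)\otimes\Sym H^1(C,\check{\mathfrak n}_\chi)^*\otimes H^*(\cF_\sigma).
\]
The torus acts trivially on $H^*(A_0)$, which has dimension $2^{\dim T}$. By Step 1, $\mathcal I$ is a sum of copies of $H^*(A_0)\otimes\Omega$. It remains to show that $\dim\mathcal I=2^{\dim T}$.

\emph{Step 3: the open orbit.}
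By \cite[Theorem 1.2.3]{DG3}, the right adjoint of $\Eis_!$ for the opposite Borel subgroup is the constant term $q_!p^*$ for $B$, up to shift. Let $Y^\nu$ be the stack of maps $s:C\to X/B$ whose $T$-bundle has degree $\nu$ and is framed at $x$. Since $J$ is proper, base change gives
\[
\mathcal I=H_c^*(Y^0,E^{-1})
\]
up to shift. Stratify $Y^0$ by the $B$-orbit containing the image of the generic point of $C$.

Consider the open orbit $X^\circ$. It is affine, so its complement is a divisor. The ideal of the complement contains a nonzero $B$-eigenfunction $f$, and $f$ has no zero on $X^\circ$. If $s$ lands generically in $X^\circ/B$, then $s^*f$ is a nonzero section of a line bundle of degree zero. So $s$ lands entirely in $X^\circ/B=\mathrm{pt}$. Only the framing remains, and this stratum is isomorphic to $T$. It contributes $H^*_c(T)$, of dimension $2^{\dim T}$.

\emph{Step 4: the other orbits.}
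Let $O=S\backslash B$ be another orbit, and put $\lambda=\lambda_O$. Stratify further by the length of the finite scheme $s^{-1}(\overline O-O)$. Each piece maps to a symmetric power of $C$. Let $Y_D^\nu$ be the fiber over a divisor $D$. It is enough to show that $H_c^*(Y_D^0,E^{-1})=0$.

Over $C'=C-D-x$, a point of $Y_D^\nu$ is an $S$-bundle. Modifying it at a point of $C'$ with relative position $t^\lambda$ gives a correspondence
\[
Y_D^0\times C'\longleftarrow\mathrm{Hk}\longrightarrow Y_D^\lambda\times C'.
\]
The two maps are smooth fibrations with fibers $L^+S\,t^{\pm\lambda}L^+S/L^+S$. The group $S$ is the semidirect product of a unipotent group and a diagonalizable group containing the image of $\lambda$. So these fibers are affine spaces. Pushing $E^{-1}$ forward to $C'$ in the two ways gives, up to shift,
\[
R\Gamma_c(Y_D^0,E^{-1})\otimes k_{C'}\simeq R\Gamma_c(Y_D^\lambda,E^{-1})\otimes\lambda(\chi)^{\pm1}|_{C'} .
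\]
Since $\lambda(\chi)$ is nontrivial on $C'$, both sides vanish. Therefore $\dim\mathcal I=2^{\dim T}$, and $\dim\Omega=1$.
\end{proof}

\section{Proof of the Main Theorems}\label{final}

\subsection{Proof of Main Theorem~\ref{B}}
By Propositions~\ref{free} and~\ref{one} and by \eqref{socle}, there is an integer $d$ such that $\bS=\cM[d]$ is a vector bundle of rank $2^{g\dim V}$ on $\Loc$. We now remove the term $\eta$ from \eqref{cliff}.

For $v\in V$, let $\partial_v$ be the odd derivation of $\Lambda=\bigwedge V$ with $\partial_v(w)=\beta(w,v)$. By \eqref{dual}, the supercommutator of $\gamma(h)$ with an element of $\Lambda$ is given by $\partial_{\res h}$. The operator $\gamma(h)$ commutes with its own square. At a point of $\Loc^\circ$, the action of $\Lambda$ is faithful and $\res$ is surjective. So \eqref{cliff} gives
\[
\partial_v\eta(v,v)=0\qquad\text{for all }v\in V .
\]

Thus $v\mapsto\eta(v,v)$ is a cycle in the Koszul complex $\bigwedge V\otimes\Sym V^*$, which is exact in positive polynomial degree. Since $\check G$ is reductive, there is an equivariant linear map $\zeta:V\to\Lambda^{\mathrm{odd}}$ with $\partial_v\zeta(v)=-\frac12\eta(v,v)$. Put
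\[
\gamma'(h)=\gamma(h)+\zeta(\res h).
\]
For $v=\res h$ we have $\zeta(v)^2=0$, and therefore
\[
\gamma'(h)^2=\tfrac12(h,h)+\tfrac12\eta(v,v)+\partial_v\zeta(v)=\tfrac12(h,h).
\]
So $\gamma'$ defines a map $\op{Cl}(\cH)\to\mathcal End(\bS)$. On each fiber it is a unital map between matrix algebras of the same size, and hence an isomorphism. \qed

\subsection{Proof of Main Theorem~\ref{A}}
Since $\res\circ\iota=0$, we still have $\gamma'(\iota v)=\ell(v)$. The exact functor $\FF[d]$ takes the terms of \eqref{resol} to the vector bundles $\bS\otimes\Sym^mV_x^*$. It takes the differentials to those of the Fock complex. There are no negative Ext groups between vector bundles, so the tower $\FF(R_m)[d]$ is the tower of stupid truncations of $\Fock(\bS)$. Its limit $\cF[d]$ is $\Fock(\bS)$. Now \eqref{limit} gives the first assertion.

Over $\Loc^\circ$, Proposition~\ref{comm} gives an action of the Clifford algebra of $H^1(C,V_\un)$. By Proposition~\ref{one}, the module has the rank of a simple module. This gives the second assertion. \qed

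\subsection{Proof of Corollary~\ref{GP}}
Let $G_0=\op{SO}_n\times\op{SO}_{n+1}$. The variety $H\backslash G_0$ is strongly tempered; see \cite{SV}. The subgroup $H$ meets the center of $G_0$ trivially, and the conditions of \S\ref{settings} pass to $H\backslash G$.

The local category of $H\backslash G_0$ is that of $L^+\op{SO}_n$-equivariant sheaves on $\Gr_{\op{SO}_{n+1}}$. Assumption~\ref{ass} for it is proved in \cite[Theorem 2.2.1 and its proof]{BFT}. The stack $LH\backslash\Gr_{G_0}$ is open and closed in $LH\backslash\Gr_G$. If an irreducible $W$ does not descend to $\check G_0$, then $W*\delta$ is supported on the complement. So the two varieties have the same Plancherel algebra, and Main Theorem~\ref{A} applies. \qed

\begin{thebibliography}{BZSV}
\bibitem[Bei]{Bei} A. Beilinson, \emph{How to glue perverse sheaves}, Lecture Notes in Math. 1289 (1987), 42--51.
\bibitem[BD]{BD} A. Beilinson and V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.
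\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.
\bibitem[BF]{BF} R. Bezrukavnikov and M. Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008), 39--72.
\bibitem[BFT]{BFT} A. Braverman, M. Finkelberg and R. Travkin, \emph{Orthosymplectic Satake equivalence}, arXiv:1912.01930.
\bibitem[CW]{CW} K. Chen and Z. Wang, \emph{Gross--Prasad conjecture in geometric Langlands}, arXiv:2610.36377.
\bibitem[DG1]{DG1} V. Drinfeld and D. Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. 23 (2013), 149--294.
\bibitem[DG2]{DG2} V. Drinfeld and D. Gaitsgory, \emph{Compact generation of the category of D-modules on the stack of $G$-bundles on a curve}, Camb. J. Math. 3 (2015), 19--125.
\bibitem[DG3]{DG3} V. Drinfeld and D. Gaitsgory, \emph{Geometric constant term functor(s)}, Selecta Math. 22 (2016), 1881--1951.
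\bibitem[FW]{FW} T. Feng and J. Wang, \emph{Geometric Langlands duality for periods}, Geom. Funct. Anal. 35 (2025).
\bibitem[GGP]{GGP} W. T. Gan, B. Gross and D. Prasad, \emph{Branching laws for classical groups: the non-tempered case}, arXiv:1911.02783.
\bibitem[GLC]{GLC} D. Arinkin, D. Beraldo, J. Campbell, L. Chen, J. F{\ae}rgeman, D. Gaitsgory, K. Lin, S. Raskin and N. Rozenblyum (in various subsets), \emph{Proof of the geometric Langlands conjecture I--V}. Parts I--III are arXiv:2405.03599, 2405.03648 and 2409.07051.
\bibitem[Kn]{Kn} F. Knop, \emph{On the set of orbits for a Borel subgroup}, Comment. Math. Helv. 70 (1995), 285--309.
\bibitem[Liu]{Liu} S. Liu, \emph{Automorphic commutator relations in relative geometric Langlands}, arXiv preprint, October 2026.
\bibitem[LW]{LW} S. Liu and Z. Wang, \emph{Higher period integrals and derivatives of $L$-functions}, arXiv:2504.00275.
\bibitem[Lys]{Lys} S. Lysenko, \emph{Global geometrised Rankin--Selberg method for $\op{GL}(n)$}, arXiv preprint, 2001.
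\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem[SW]{SW} Y. Sakellaridis and J. Wang, \emph{Intersection complexes and unramified $L$-factors}, J. Amer. Math. Soc. 35 (2022), 799--910.
\end{thebibliography}

\end{document}
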